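\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bH}{\mathbf H}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Si}{Si}

\begin{document}

\title[Multi-Parameter Ergodic Hilbert Transforms]{Pointwise Convergence and Divergence of Multi-Parameter Ergodic Hilbert Transforms}
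\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions for the almost everywhere convergence of
\[
\sum_{1\le |t_1|\le N_1,\dots,1\le |t_k|\le N_k}\frac{f\big(T_1^{P_1(t)}\cdots T_d^{P_d(t)}x\big)}{t_1\cdots t_k},
\]
where $T_1,\dots,T_d$ are commuting measure-preserving transformations. We treat all monomial mappings $P$ in any number of variables and all polynomial mappings in two variables. Under the condition, the maximal inequality and pointwise convergence hold on $L^p$ for every $1<p<\infty$. Otherwise a generic bounded function diverges almost everywhere in every free system. The condition is strictly stronger than the one for $\ell^p$-boundedness: for $P=(t_1,t_1^2t_2)$ the dyadic square sums converge in norm but can diverge almost everywhere. The same obstruction occurs for the Euclidean double Hilbert transform along a polynomial surface.
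\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ergodic Hilbert transform
\[
\lim_{N\to\infty}\sum_{1\le|t|\le N}\frac{f(T^tx)}{t}
\]
exists almost everywhere by a theorem of Cotlar \cite{Co}, the singular companion of Birkhoff's theorem. The two theories remain parallel when $T^t$ is replaced by a polynomial iterate. Bourgain \cite{B} proved that the averages converge. For the singular sums, Arkhipov and Oskolkov \cite{AO} bounded the multiplier, Ionescu and Wainger \cite{IW} proved $\ell^p$-boundedness, and Mirek, Stein and Trojan \cite{MST} obtained almost everywhere convergence.

We study the problem with several parameters. A \emph{system} is a $\sigma$-finite measure space $(X,\mu)$ with commuting invertible measure-preserving maps $T_1,\dots,T_d$. We write $T^v=T_1^{v_1}\cdots T_d^{v_d}$ and $e(\theta)=e^{2\pi i\theta}$. Let
\[
P(t)=\sum_{m\in\Lambda(P)}v_m\,t^m,\qquad v_m\in\Z^d\setminus\{0\},
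\]
be a polynomial mapping in $t=(t_1,\dots,t_k)$. There is no loss in assuming $P(0)=0$. For $N\in\N^k$ put
\[
\bH^P_Nf(x)=\sum_{1\le|t_i|\le N_i}\frac{f(T^{P(t)}x)}{t_1\cdots t_k},
\qquad
H^P_N(\xi)=\sum_{1\le|t_i|\le N_i}\frac{e(\xi\cdot P(t))}{t_1\cdots t_k}.
\]

The corresponding averages converge almost everywhere as $\min N\to\infty$ for \emph{every} $P$. This is due to Bourgain, Mirek, Stein and Wright \cite{BMSW} for $d=1$, and to Hejna-\L y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{HKLMSW} in general. For the singular sums some restriction is needed, since Garaev \cite{G} showed that $H_N^P$ is unbounded when $P=t_1t_2$. Kim and Song \cite{KS1,KS2} proved $\ell^p$-boundedness for large classes of mappings, and asked for which $P$ the limit exists and is bounded \cite[Question 1.1]{KS2}. Their results concern the operators and their multipliers. They do not control $\sup_N|\bH^P_Nf|$, and they leave open the multi-parameter form of Cotlar's theorem.

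The one-parameter theory suggests that unboundedness of the multiplier should be the only obstruction to pointwise convergence. We show that there is a second obstruction, and we determine exactly when it occurs.

\subsection{Evenness Conditions}
As in \cite{KS2}, a set $\Omega\subset\Z_+^k$ is \emph{odd} if all components of $\sum_{m\in\Omega}m$ are odd.

\begin{theorem}[Kim and Song \cite{KS2}]\label{thm:KS}
Let $P(t)=(t^m)_{m\in\Lambda}$. Then $H^P_N(\xi)$ is bounded in $N$ and $\xi$ if and only if $\Lambda$ has no odd subset or each $m\in\Lambda$ has at most one odd component. In that case the limit operator is bounded on $\ell^p$ for $1<p<\infty$.
\end{theorem}

Pointwise convergence is governed by a more restrictive condition.

\begin{definition}
An exponent $m$ is \emph{pure} if it is a multiple of a unit vector $\be_i$. A set $\Lambda$ is \emph{split} if each of its elements is pure or belongs to $(2\Z)^k$. It is \emph{admissible} if it is split or has no odd subset.
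\end{definition}

\begin{definition}\label{def:good}
The mapping $P$ is \emph{good} if for every system, every $1<p<\infty$ and every $f\in L^p(X)$,
\[
\Big\|\sup_{N\in\N^k}|\bH^P_Nf|\Big\|_p\le C_{P,p}\|f\|_p,
\]
and $\bH^P_Nf$ converges almost everywhere (hence also in $L^p$) as $\min N\to\infty$.

The mapping $P$ is \emph{bad} if for every free system on a standard probability space,
\begin{equation}\label{eq:div}
\limsup_{\min N\to\infty}|\bH^P_Nf(x)|=\infty\quad\text{almost everywhere}
\end{equation}
for all $f$ in a dense $G_\delta$ subset of $L^\infty(X)$, and likewise of $C(X)$ when $X$ is compact metric and $\mu$ is Borel.
\end{definition}

By transference, the maximal operator of a bad mapping is unbounded on every $\ell^p(\Z^d)$, $1<p<\infty$.

\subsection{Statement of Main Theorems}

\begin{main}\label{mt1}
Let $\Lambda\subset\Z_+^k\setminus\{0\}$ be finite and $P(t)=(t^m)_{m\in\Lambda}$.
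\begin{enumerate}
\item[(i)] If $\Lambda$ is admissible, then $P$ is good.
\item[(ii)] If $\Lambda$ is not admissible, then $P$ is bad.
\end{enumerate}
\end{main}

Thus $(t_1,t_2,t_1^2t_2^2)$ is good and $(t_1,t_2,t_1^2t_2)$ is bad, although both satisfy Theorem \ref{thm:KS}. The divergence is not caused by eccentric rectangles.

\begin{theorem}\label{thm:sq}
For $P(t)=(t_1,t_1^2t_2)$, the conclusion \eqref{eq:div} holds with $N$ restricted to the dyadic squares $(2^n,2^n)$. In particular, if $1,\alpha,\beta$ are rationally independent, then a generic $f\in C(\T)$ satisfies
\[
\limsup_{n\to\infty}\Big|\sum_{1\le|s|,|t|\le 2^n}\frac{f(x+s\alpha+s^2t\beta)}{st}\Big|=\infty\quad\text{for almost every }x.
\]
\end{theorem}

These sums converge in $L^2$, because the dyadic pieces of the multiplier are absolutely summable with a uniform bound \cite{KS2}.

For a general mapping the criterion involves the coefficients. Call $w\in\R^k$ \emph{generic} if $m\mapsto w\cdot m$ is injective on $\Lambda(P)$. The \emph{leading exponent} of a nonzero polynomial $\xi\cdot P$ is its exponent with the largest value of $w\cdot m$. Put
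\[
\Lambda_w(P)=\{\text{leading exponents of the nonzero polynomials }\xi\cdot P,\ \xi\in\R^d\}.
\]
Only finitely many sets $\Lambda_w(P)$ occur, and each is computed by Gaussian elimination.

\begin{main}\label{mt2}
Let $P:\Z^2\to\Z^d$ be any polynomial mapping.
\begin{enumerate}
\item[(i)] If $\Lambda_w(P)$ is admissible for every generic $w\in(0,\infty)^2$, then $P$ is good.
\item[(ii)] Otherwise $P$ is bad.
\end{enumerate}
\end{main}

For a scalar polynomial $\Phi(t_1,t_2)$, the leading exponents are the vertices of the Newton polygon $\operatorname{conv}(\Lambda(\Phi)-[0,\infty)^2)$. This gives the two classical cases.

\begin{corollary}
\begin{enumerate}
\item[(a)] The mapping $P=\Phi$ is good if and only if no vertex is $(\mathrm{odd},\mathrm{odd})$.
\item[(b)] If $\Phi$ has no linear terms, then $P=(t_1,t_2,\Phi)$ is good if and only if every vertex off the coordinate axes is $(\mathrm{even},\mathrm{even})$.
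\end{enumerate}
\end{corollary}

Part (a) is the two-parameter singular counterpart of \cite{BMSW}. In case (b), the absence of $(\mathrm{odd},\mathrm{odd})$ vertices already gives $\ell^p$-boundedness \cite{KS1}.

The following statements hold for all $k$. They contain Main Theorem \ref{mt1} and part (ii) of Main Theorem \ref{mt2}, since $\bH_N^P=0$ when $\Lambda(P)$ has no odd subset (see \eqref{eq:parity}).

\begin{theorem}\label{thm:gen}
Let $P:\Z^k\to\Z^d$ be a polynomial mapping.
\begin{enumerate}
\item[(i)] If $\Lambda(P)$ is split, then $P$ is good.
\item[(ii)] If $\Lambda_w(P)$ is not admissible for some generic $w\in(0,\infty)^k$, then $P$ is bad.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not classify all polynomial mappings in three or more variables. There the converse of (ii) fails. For $P=t_1t_2+t_3$ every $\Lambda_w(P)$ is admissible, but $H^P_N$ contains Garaev's sum as a factor and is unbounded near $\xi=0$.
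\end{remark}

\subsection{A Related Problem: Euclidean Principal Values}
For a real polynomial mapping $P$ with $P(0)=0$, let
\[
\mathcal H^P_\varepsilon f(x)=\int_{\varepsilon_i<|t_i|<1}f(x+P(t))\,\frac{dt}{t_1\cdots t_k}.
\]
Ricci and Stein \cite{RS} and Carbery, Wainger and Wright \cite{CWW} gave criteria for the $L^p$-boundedness of such transforms. The surface $(t_1,t_2,t_1^2t_2)$ satisfies both criteria. Nevertheless its principal value can fail to exist almost everywhere.

\begin{theorem}\label{thm:euc}
Suppose that $\Lambda_w(P)$ is not admissible for some generic $w\in(-\infty,0)^k$. Then a generic $f\in C_0(\R^d)$ satisfies $\limsup_{\varepsilon\to0}|\mathcal H^P_\varepsilon f(x)|=\infty$ for almost every $x$.
\end{theorem}

\subsection{Organization}
Section \ref{s2} explains the ideas and their sources, and Section \ref{s3} contains the preliminaries. Theorem \ref{thm:gen}(i) is proved in Section \ref{s4} and Main Theorem \ref{mt2}(i) in Section \ref{s5}. All divergence results are proved in Section \ref{s6}. Two lemmas from Section \ref{s3} are proved in Section \ref{s7}.

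\section{Overview of the Method and Main Idea}\label{s2}

\noindent\textbf{The obstruction.}
Take $P=(t_1,t_1^2t_2)$ and small $\xi_1,\xi_2>0$. The sum $H_N^P(\xi)$ comes essentially from the single scale
\[
|t_1|\approx 1/\xi_1,\qquad |t_2|\approx\xi_1^2/\xi_2 .
\]
This explains why the multiplier is bounded. However, the truncation $|t_2|\le N_2$ then acts like the projection onto the region $\xi_2\ge\xi_1^2/N_2$. One can choose frequencies that increase rapidly in both coordinates and yet enter these regions in any prescribed order. The partial sums therefore imitate a rearranged martingale, which can diverge.

The rearrangement is the classical one for the Haar system (see \cite{O}). Karagulyan \cite{Ka} used it for directional Hilbert transforms, and Guo, Roos, Seeger and Yung \cite{GRSY} extended his argument to families of curves. Here the same phenomenon arises from the truncations of one fixed operator.

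\medskip\noindent\textbf{Split mappings.}
If $\Lambda(P)$ is split, the odd part of the phase in $t_i$ does not depend on the other variables. The relevant scale of $t_i$ is then determined by a single coefficient, and a truncation acts like a frequency cutoff in that coefficient near rationals. Products of such cutoffs obey a maximal inequality. To prove this we separate small and large scales, following Bourgain \cite{B} and \cite{MST}.

\medskip\noindent\textbf{Two parameters.}
Finitely many rays divide the quadrant of dyadic scales into sectors. Deep inside a sector, $P$ behaves like the monomial mapping given by $\Lambda_w(P)$. Near an interior ray, the scales lie on few lines, and each line is a one-parameter problem. Near an axis we freeze the small variable and use the major-arc rigidity argument of \cite{KS2,HKLMSW}. We adapt it so that it holds for all scales of the large variable simultaneously.

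\section{Preliminaries}\label{s3}

\noindent\textbf{Notation.}
We write $\N=\{1,2,\dots\}$, $\Z_+=\N\cup\{0\}$, $|j|=j_1+\dots+j_k$ and $\Delta=\deg P$, and we set $v_m=0$ for $m\notin\Lambda(P)$. Inequalities between vectors are componentwise. The set of rationals with denominator at most $2^\ell$ is $\cQ_\ell$.

Fix an even integer $p_0\ge4$. It suffices to treat $p_0'<p<p_0$. Constants $C,c>0$ may depend on $k,d,\Delta,p,p_0$ and on an arbitrarily small $\epsilon>0$. Only in Sections \ref{s5} and \ref{s6} may they depend on the coefficients of $P$.

A \emph{multiplier} is a smooth function $D(\xi)=\sum_vc_v\,e(\xi\cdot v)$ on $\T^d$ with values in a finite-dimensional Hilbert space. It acts by $D(T)f=\sum_vc_v\,f\circ T^v$. On $L^2$ we also allow bounded Borel functions $D$, by the spectral theorem. For a family $D=(D_j)_{j\in\N^k}$, let $\cR_p(D)$ and $\cM_p(D)$ be the best constants in
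\begin{align*}
\Big\|\Big(\sum_j|D_j(T)f_j|^2\Big)^{1/2}\Big\|_p&\le\cR_p(D)\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p,\\
\Big\|\sup_{n\in\N^k}\Big|\sum_{j\le n}D_j(T)f\Big|\Big\|_p&\le\cM_p(D)\|f\|_p .
\end{align*}
We adopt the convention that $\cM_p(D)=\infty$ unless $\sum_{j\le n}D_j(T)f$ converges almost everywhere as $\min n\to\infty$, for every $f\in L^p$. By dominated convergence, $\cM_p$ is countably subadditive. The quantity $\cR_p$ is submultiplicative and obeys Riesz--Thorin interpolation, and $\cR_2(D)\le\sup_{j,\xi}|D_j(\xi)|$.

A \emph{block of scale} $j\in\N^k$ is a product $I$ of intervals $[a_i,b_i)\subset[2^{j_i-1},2^{j_i})$ with integer endpoints. We write $|t|\in I$ for $(|t_1|,\dots,|t_k|)\in I$. For a real polynomial $Q$ put
\[
\Sigma_I(Q)=\sum_{|t|\in I}\frac{e(Q(t))}{t_1\cdots t_k},\qquad
\cI_I(Q)=\int_{|t|\in I}\frac{e(Q(t))}{t_1\cdots t_k}\,dt .
\]
Both have modulus at most $2^k$. As in \cite{KS2}, summation over the $2^k$ sign changes of $t$ turns $e(\sum_{m\in\Lambda}\theta_mt^m)/(t_1\cdots t_k)$ into
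\begin{equation}\label{eq:parity}
\frac{2^k}{t_1\cdots t_k}\sum_{\Omega\subset\Lambda\text{ odd}}\ \prod_{m\in\Omega}i\sin(2\pi\theta_mt^m)\prod_{m\in\Lambda\setminus\Omega}\cos(2\pi\theta_mt^m).
\end{equation}

\subsection{Three Known Theorems}

\begin{theorem}[\cite{HKLMSW}]\label{thm:A}
For $1<q\le\infty$ and any system,
\[
\Big\|\sup_{M\in\N^k}\frac1{M_1\cdots M_k}\sum_{1\le t_i\le M_i}|f|\circ T^{P(t)}\Big\|_q\le C\|f\|_q,
\]
where $C$ depends only on $k,d,q$ and $\Delta$.
\end{theorem}

The next result is the Ionescu--Wainger theorem for canonical fractions.

\begin{theorem}[\cite{KMPWW,KMSZ}]\label{thm:B}
There is $A_0=A_0(p_0)\in\N$ with the following property. Let $\ell\in\N$, and let $\varphi$ be a Fourier multiplier on $L^{p_0}(\R)$ of norm at most one, supported in $|\beta|\le2^{-A_0\ell}$. Then $\sum_{\rho\in\cQ_\ell}\varphi(\theta-\rho)$ is a Fourier multiplier on $\ell^p(\Z)$ of norm $O(2^{\epsilon\ell})$, for $p_0'\le p\le p_0$.
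\end{theorem}

Finally we use Weyl's inequality in several variables. It is the case $G/\Gamma=\T$ of \cite[Theorem 8.6]{GT}, as corrected in the erratum.

\begin{theorem}\label{thm:C}
Let $Q=\sum_{|m|\le\Delta}\theta_mt^m$ and $0<\delta<1/2$. Suppose that the average of $e(Q)$ over $\prod_i\{1,\dots,M_i\}$ has modulus at least $\delta$. Then either $\min M\le\delta^{-C}$, or some positive integer $q\le\delta^{-C}$ satisfies $\operatorname{dist}(q\theta_m,\Z)\le\delta^{-C}M^{-m}$ for all $m\ne0$.
\end{theorem}

\subsection{Basic Reduction}
Let $r\in\Z_+^k$. If $j_i>r_i$ for all $i$, cut each $[2^{j_i-1},2^{j_i})$ into $2^{r_i}$ equal intervals. This gives $2^{|r|}$ blocks $I(j,r,u)$, and we define the vector
\[
H^r_j(\xi)=\big(\Sigma_{I(j,r,u)}(\xi\cdot P)\big)_u .
\]
For all other $j$ put $H_j^r=0$. The moduli of the entries add up to at most $2^k$, so
\begin{equation}\label{eq:vec}
|H_j^r(\xi)|^2\le2^k\max_u|\Sigma_{I(j,r,u)}(\xi\cdot P)|\lesssim2^{-|r|}.
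\end{equation}
Moreover,
\begin{equation}\label{eq:R}
\cR_p(H^r)\lesssim1\qquad(1<p<\infty).
\end{equation}
Indeed, $|H^r_j(T)f|$ is dominated by a constant times a sum of $2^k$ positive averages $A_j|f|$ of the kind in Theorem \ref{thm:A}. Their adjoints are of the same kind. For $p\ge2$, use $(A_j|f_j|)^2\le A_j|f_j|^2$ and test against $L^{(p/2)'}$. For $p<2$, use duality.

\begin{lemma}\label{lem:red}
If $\cM_p(H^r)\lesssim2^{-c|r|}$ for all $r\in\Z_+^k$, then the maximal inequality and almost everywhere convergence hold for $\bH_N^P$ on $L^p$.
\end{lemma}

\begin{proof}
Let $2^{n_i}\le N_i+1<2^{n_i+1}$. By binary expansion, $[2^{n_i},N_i+1)$ is a disjoint union of dyadic intervals, at most one of each length $2^{n_i-r_i}$, $1\le r_i\le n_i$. Hence $\bH_N^Pf=\sum_rX_{N,r}$, where $X_{N,0}=\sum_{j\le n}H^0_j(T)f$. For $r\ne0$, the term $X_{N,r}$ is zero or one entry of the sum of $H_j^r(T)f$ over
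\[
j_i\le n_i\ \text{ if }r_i=0,\qquad j_i=n_i+1\ \text{ if }r_i>0 .
\]
This sum is an iterated difference of at most $2^k$ rectangular partial sums. So $X_{N,r}\to0$ almost everywhere for $r\neq0$, and $\|\sup_N|X_{N,r}|\|_p\lesssim2^{-c|r|}\|f\|_p$ for all $r$. Now sum over $r$.
\end{proof}

\subsection{Weyl Sums with Product Kernels}

\begin{lemma}\label{lem:W}
There is $C_0=C_0(k,\Delta)\in\N$ with the following property. Let $Q=\sum_{|m|\le\Delta}\theta_mt^m$, let $I$ be a block of scale $j$, and let $\ell\in\N$. Suppose that $\min j\ge C_0\ell$ and $|\Sigma_I(Q)|\ge2^{-\ell}$. Then there are $q\le2^{C_0\ell}$ and integers $a_m$ such that the numbers $\beta_m=\theta_m-a_m/q$, $m\neq0$, satisfy
\begin{enumerate}
\item[(1)] $|\beta_m|2^{m\cdot j}\le2^{C_0\ell}$ for all $m$;
\item[(2)] $|\cI_I(\sum_m\beta_mt^m)|\ge2^{-\ell-1}$;
\item[(3)] for each $i$ there is $m$ with $m_i$ odd and $|\beta_m|2^{m\cdot j}\ge2^{-C_0\ell}$.
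\end{enumerate}
\end{lemma}

\subsection{Arithmetic Cutoffs}
Put $A=A_0+5$. For $\ell,n\in\N$, call $\theta\in\R$ \emph{$(\ell,n)$-critical} if
\[
n\le A\ell,\qquad\text{or}\qquad 2^{-\ell}\le2^n|\theta-\rho|\le2^\ell\ \text{ for some }\rho\in\cQ_\ell .
\]
This property persists when $\ell$ increases. Let $\psi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Set
\[
\varphi_{\ell,n}(\beta)=\psi(2^{n-\ell-1}\beta)-\psi(2^{n+\ell}\beta),\qquad
\Gamma_{\ell,n}(\theta)=\begin{cases}1,&n\le A\ell,\\ \sum_{\rho\in\cQ_\ell}\varphi_{\ell,n}(\theta-\rho),&n>A\ell.\end{cases}
\]
The summands have disjoint supports, so $0\le\Gamma_{\ell,n}\le1$. The function $\Gamma_{\ell,n}$ equals $1$ at $(\ell,n)$-critical points and vanishes at points that are not $(\ell+1,n)$-critical. In particular,
\begin{equation}\label{eq:nest}
\Gamma_{\ell,n}\Gamma_{\ell+1,n}=\Gamma_{\ell,n}.
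\end{equation}

\begin{definition}
A \emph{gate} is a family $g_{j,\ell}$ $(j\in\N^k,\ \ell\in\N)$ of one of the following two types.
\begin{itemize}
\item \emph{Product gate:} $g_{j,\ell}(\xi)=\prod_{i=1}^k\Gamma_{\ell,a_ij_i}(\xi\cdot u_i)$, where $a_i\in\N$ and $u_i\in\Z^d$.
\item \emph{Strip gate} $(k=2)$: $g_{j,\ell}(\xi)=\one_{\{|j_1w_2-j_2w_1|\le\ell\}}\,\Gamma_{\ell,m\cdot j}(\xi\cdot u)$, where $w,m\in\Z_+^2$, $m\cdot w>0$ and $u\in\Z^d$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:gate}
For every gate, every family $D$ and $p_0'\le p\le p_0$,
\[
\cR_p\big((g_{j,\ell})_j\big)\lesssim2^{\epsilon\ell},\qquad
\cM_p\big((D_jg_{j,\ell})_j\big)\lesssim2^{\epsilon\ell}\cR_p(D).
\]
The constants depend only on $k,p_0$ and $\epsilon$.
\end{lemma}

Lemmas \ref{lem:W} and \ref{lem:gate} are proved in Section \ref{s7}.

\section{Major Arc Estimates and Split Mappings}\label{s4}

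\subsection{Summation over the Levels}
For a finite set $\mathfrak G$ of gates put
\[
B_{j,\ell}=\prod_{g\in\mathfrak G}(1-g_{j,\ell}),\qquad B_{j,0}=1 .
\]
By \eqref{eq:nest}, $B_{j,\ell}B_{j,\ell-1}=B_{j,\ell}$. By Lemma \ref{lem:gate}, $\cR_p((B_{j,\ell})_j)\lesssim2^{\epsilon\ell}$.

\begin{proposition}\label{prop:sum}
Let $\ell_j\in\N$ be given for each $j$. Suppose that
\[
|D_j|\le\delta\lesssim1,\qquad |D_jB_{j,\ell}|\lesssim2^{-c\ell}\quad(1\le\ell\le\ell_j),
\]
and that $\cR_{p_0}(D),\cR_{p_0'}(D)\le K$, where $K\ge1$. Then for $p_0'<p<p_0$,
\[
\cM_p\big(D_j(1-B_{j,\ell_j})\big)\lesssim K\delta^{c'} .
\]
For $p=2$, the hypothesis on $K$ and the factor $K$ can be omitted, and $D_j$ may be Borel. The constants depend on $\mathfrak G$ only through its cardinality.
\end{proposition}

\begin{proof}
Enumerate the gates as $g^1,g^2,\dots$. Then
\[
1-B_{j,\ell_j}=\sum_{\ell\le\ell_j}B_{j,\ell-1}(1-B_{j,\ell}),\qquad
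1-B_{j,\ell}=\sum_\nu g^\nu_{j,\ell}\prod_{\nu'<\nu}(1-g^{\nu'}_{j,\ell}).
\]
Thus $D_j(1-B_{j,\ell_j})=\sum_{\ell,\nu}D_j^{\ell,\nu}g^\nu_{j,\ell}$, where
\[
D_j^{\ell,\nu}=\one_{\{\ell\le\ell_j\}}D_jB_{j,\ell-1}\prod_{\nu'<\nu}(1-g^{\nu'}_{j,\ell}).
\]
We have $\cR_2(D^{\ell,\nu})\lesssim\min(\delta,2^{-c\ell})\le\delta^{1/2}2^{-c\ell/2}$. At the exponents $p_0$ and $p_0'$ we have the bound $O(K2^{\epsilon\ell})$. Interpolation, with $\epsilon$ small, gives $\cR_p(D^{\ell,\nu})\lesssim K\delta^{c'}2^{-c'\ell}$. Apply Lemma \ref{lem:gate} and sum over $\ell$ and $\nu$. For $p=2$ no interpolation is needed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}(i)}
Let $\mathfrak G_P$ consist of the product gates with $1\le a_i\le\Delta$ and $u_i=v_{a_i\be_i}$.

\begin{lemma}\label{lem:split}
Let $\Lambda(P)$ be split and $\mathfrak G=\mathfrak G_P$. For every block $I$ of scale $j$ and every $\ell$,
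\[
|\Sigma_I(\xi\cdot P)|\,B_{j,\ell}(\xi)\lesssim2^{-c\ell}.
\]
Also $B_{j,\ell}=0$ when $\ell\ge\max j$.
\end{lemma}

\begin{proof}
The last claim follows from the gate with all $a_i=1$. For the first, it suffices to show that $|\Sigma_I(\xi\cdot P)|\ge2^{-\ell}$ implies $B_{j,C\ell}(\xi)=0$.

Fix $i$. For some choice of the other variables, the one-dimensional sum in $t_i$ has modulus at least $2^{-\ell-k}$. Since $\Lambda(P)$ is split, the coefficient of $t_i^a$ in its phase equals $\xi\cdot v_{a\be_i}$ whenever $a$ is odd. If $j_i\ge C_0(\ell+k)$, parts (1) and (3) of Lemma \ref{lem:W} give an odd $a_i$ for which $\xi\cdot v_{a_i\be_i}$ is $(C\ell,a_ij_i)$-critical. For smaller $j_i$ this is automatic with $a_i=1$. The product gate with these $a_1,\dots,a_k$ equals $1$ at level $C\ell$.
\end{proof}

By \eqref{eq:vec}, \eqref{eq:R} and Lemma \ref{lem:split}, Proposition \ref{prop:sum} applies to $D=H^r$ with $\ell_j=\max j$, $\delta\approx2^{-|r|/2}$ and $K\approx1$. It gives $\cM_p(H^r)\lesssim2^{-c|r|}$. Lemma \ref{lem:red} completes the proof.\qed

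\section{Two-Parameter Case: Proof of Main Theorem \ref{mt2}(i)}\label{s5}

Let $k=2$, and assume that every $\Lambda_w(P)$ with generic $w>0$ is admissible. Let $\mathfrak G$ consist of $\mathfrak G_P$ and all strip gates with
\[
w,m\in\{0,\dots,\Delta\}^2,\qquad m\cdot w>0,\qquad u=v_m .
\]
In this section $B_{j,\ell}$ refers to this set $\mathfrak G$. Put $\ell_j=C_2\min j$, where the integer $C_2$ is fixed in Lemma \ref{lem:rig}. We decompose
\[
H_j^r=H_j^r(1-B_{j,\ell_j})+H_j^rB_{j,\ell_j}.
\]
By Lemma \ref{lem:red}, it suffices to bound $\cM_p$ of each term by $C2^{-c|r|}$.

\subsection{Major Arc Estimate}

\begin{lemma}\label{lem:maj}
There is $C_1=C_1(P)$ such that, for any block $I$ of scale $j$ with $\min j>C_1\ell$, the inequality $|\Sigma_I(\xi\cdot P)|\ge2^{-\ell}$ implies $B_{j,C_1\ell}(\xi)=0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:W} with $\theta_m=\xi\cdot v_m$. By (1) and (3), some $\theta_m$ is $(C_0\ell,m\cdot j)$-critical. If $|j_1w_2-j_2w_1|\le C_1\ell$ for some $w\in\{1,\dots,\Delta\}^2$, the strip gate with these $w$ and $m$ equals $1$, and we are done. Otherwise, since also $\min j>C_1\ell$, we have
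\begin{equation}\label{eq:far}
|(m-m')\cdot j|>C_1\ell\qquad\text{for all distinct }m,m'\in\{0,\dots,\Delta\}^2 .
\end{equation}
In particular $j$ is a generic weight. Put $\Lambda_j=\Lambda_j(P)$. The space $\{\zeta\cdot P:\zeta\in\R^d\}$ has a reduced echelon basis
\[
Q_m=t^m+\sum_{m'\notin\Lambda_j,\ m'\cdot j<m\cdot j}c_{m,m'}t^{m'},\qquad m\in\Lambda_j .
\]
The $c_{m,m'}$ belong to a finite set of rationals depending only on $P$; we set $c_{m,m'}=0$ for the remaining $m'\notin\Lambda_j$. For $m'\notin\Lambda_j$ we have $\theta_{m'}=\sum_{m\in\Lambda_j}c_{m,m'}\theta_m$. Therefore
\[
\beta_{m'}-\sum_{m\in\Lambda_j}c_{m,m'}\beta_m
\]
is a rational with denominator $O(2^{C_0\ell})$. By (1), its modulus is $O(2^{(C_0-C_1)\ell})$. It is thus zero if $C_1$ is large. Using (1) and \eqref{eq:far}, we obtain for $|t|\in I$
\[
\sum_m\beta_mt^m=\sum_{m\in\Lambda_j}\beta_mQ_m(t)=\sum_{m\in\Lambda_j}\beta_mt^m+O(2^{(C_0-C_1)\ell}).
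\]
Now (2) gives $|\cI_I(\sum_{m\in\Lambda_j}\beta_mt^m)|\ge2^{-\ell-2}$. By \eqref{eq:parity}, $\Lambda_j$ has an odd subset. Being admissible, it is split.

Fix $i\in\{1,2\}$. The last integral vanishes if we delete the terms with $m_i$ odd. Hence some $m\in\Lambda_j$ with $m_i$ odd satisfies $|\beta_m|2^{m\cdot j}\gtrsim2^{-\ell}$. As $\Lambda_j$ is split, $m=a_i\be_i$. So $\xi\cdot v_{a_i\be_i}$ is $(C_1\ell,a_ij_i)$-critical for $i=1,2$, and a product gate equals $1$.
\end{proof}

For $\ell\le\ell_j$, apply the lemma with $\lfloor\ell/(2C_1C_2)\rfloor$ in place of $\ell$; if this number is zero, use the trivial bound. We obtain $|\Sigma_I(\xi\cdot P)|B_{j,\ell}(\xi)\lesssim2^{-c\ell}$. By \eqref{eq:vec}, \eqref{eq:R} and Proposition \ref{prop:sum},
\[
\cM_p\big(H_j^r(1-B_{j,\ell_j})\big)\lesssim2^{-c|r|}.
\]

\subsection{One-Parameter Estimate}
It remains to treat $H_j^rB_{j,\ell_j}$. We consider $j=(n,h)$ with $n\ge h$. The case $j_1<j_2$ is handled in the same way after exchanging the variables. Fix $h$ and put
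\[
R_n^h=\one_{\{n\ge h\}}H^r_{(n,h)}B_{(n,h),C_2h}.
\]
This vanishes unless $h>r_2$. It is therefore enough to prove the one-parameter bound
\begin{equation}\label{eq:goal}
\cM_p\big((R_n^h)_n\big)\lesssim2^{-c(h+r_1)}.
\end{equation}
Freezing $t_2=s$, we write
\begin{equation}\label{eq:slice}
R_n^h=\sum_{2^{h-1}\le|s|<2^h}\frac{D_n^s}{s},\qquad D_n^s=\one_{\{n\ge h\}}S_n^s\,B_{(n,h),C_2h}.
\end{equation}
Here $S_n^s$ is the vector $H_n^{r_1}$ of the one-variable mapping $P(\cdot,s)$, placed in the entries $u$ whose second interval contains $|s|$.

Every exponent in one variable is pure, and the constant term $P(0,s)$ contributes only an isometry. So \eqref{eq:vec}, \eqref{eq:R} and Lemma \ref{lem:split} apply to $S^s_n$, with constants independent of $s$. The factor $B_{(n,h),C_2h}$ lies in $[0,1]$ and costs $O(2^{\epsilon h})$ in $\cR_{p_0}$ and $\cR_{p_0'}$. Apply Proposition \ref{prop:sum} with $k=1$, the gates of $P(\cdot,s)$ and $\ell_n=n$. It gives
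\begin{align}
\cM_p(D^s)&\lesssim2^{\epsilon h-cr_1}\qquad(p_0'<p<p_0),\label{eq:loss}\\
\cM_2(D^s\one_E)&\lesssim\sup_{n,\ \xi\in E}|D_n^s(\xi)|^{c}\qquad(E\subset\T^d\text{ Borel}).\label{eq:loc}
\end{align}

\subsection{Major Arc Rigidity}
Define the exceptional sets
\[
E_s=\Big\{\xi:\ \sup_n|D_n^s(\xi)|>2^{-h}\Big\},\qquad 2^{h-1}\le|s|<2^h .
\]

\begin{lemma}\label{lem:rig}
If $C_2$ is large in terms of $\Delta$, then each $\xi$ belongs to at most $\Delta$ of the sets $E_s$.
\end{lemma}

\begin{proof}
Suppose that $|D_{n_i}^{s_i}(\xi)|>2^{-h}$ for distinct $s_0,\dots,s_\Delta$, labelled so that $n_0=\min_in_i$. Then $B_{(n_0,h),C_2h}(\xi)\ne0$. The strip gates with $w=(1,0)$ show that
\begin{equation}\label{eq:not}
\xi\cdot v_{(a,b)}\ \text{ is not }(C_2h,\,an_0+bh)\text{-critical}\qquad(1\le a\le\Delta,\ 0\le b\le\Delta).
\end{equation}
In particular $n_0>C_2h$.

By \eqref{eq:vec}, for each $i$ there is a block $I_i$ of scale $n_i$ with $|\Sigma_{I_i}(\xi\cdot P(\cdot,s_i))|\ge2^{-3h}$. The coefficient of $t_1^a$ in $\xi\cdot P(t_1,s)$ is
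\[
\theta_a(s)=\sum_{b=0}^\Delta(\xi\cdot v_{(a,b)})s^b .
\]
Lemma \ref{lem:W}, with $k=1$ and $\ell=3h$, gives for all $a\ge1$ and all $i$
\[
\theta_a(s_i)=\rho_{a,i}+\beta_{a,i},\qquad\rho_{a,i}\in\cQ_{3C_0h},\qquad|\beta_{a,i}|\le2^{3C_0h-an_0}.
\]
By part (3) of that lemma, we can fix $a\ge1$ with $|\beta_{a,0}|\ge2^{-3C_0h-an_0}$.

Let $\sum_b\rho_bs^b$ and $\sum_b\gamma_bs^b$ be the polynomials of degree at most $\Delta$ that take the values $\rho_{a,i}$ and $\beta_{a,i}$, respectively, at the points $s_i$. Then $\xi\cdot v_{(a,b)}=\rho_b+\gamma_b$. The $s_i$ are distinct integers of modulus less than $2^h$. Lagrange's formula therefore gives $\rho_b\in\cQ_{Ch}$ and $|\gamma_b|\le2^{Ch-an_0}$, with $C=C(\Delta)$. On the other hand, $\sum_b\gamma_bs_0^b=\beta_{a,0}$, so $|\gamma_b|\ge2^{-Ch-an_0}$ for some $b$. This contradicts \eqref{eq:not} once $C_2\ge C+\Delta$.
\end{proof}

In the $s$-th term of \eqref{eq:slice}, split $f=\one_{E_s^c}(T)f+\one_{E_s}(T)f$. By \eqref{eq:loc}, the Cauchy--Schwarz inequality and Lemma \ref{lem:rig},
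\begin{align*}
\Big\|\sup_N\Big|\sum_{n\le N}R_n^h(T)f\Big|\Big\|_2
&\lesssim2^{-ch}\|f\|_2+2^{-h}\sum_s\|\one_{E_s}(T)f\|_2\\
&\lesssim(2^{-ch}+2^{-h/2})\|f\|_2 .
\end{align*}
By \eqref{eq:slice} and \eqref{eq:loss}, we also have $\cM_p(R^h)\lesssim2^{\epsilon h-cr_1}$ for all $p_0'<p<p_0$; this includes almost everywhere convergence. Interpolating the two bounds for the maximal operator, with $\epsilon$ small, proves \eqref{eq:goal}. This completes the proof of Main Theorem \ref{mt2}(i).\qed

\section{Necessity Proof}\label{s6}

Assume that $\Lambda_w(P)$ is not admissible for some generic $w>0$.

\subsection{The Limiting Multiplier}

\begin{lemma}\label{lem:comb}
A set $\Lambda$ that is not admissible contains an odd subset $\Omega$ whose elements are linearly independent modulo $2$ and are not all pure.
\end{lemma}

\begin{proof}
A minimal odd subset is independent modulo $2$, since a subfamily with sum in $(2\Z)^k$ could be deleted. If all its elements are pure, it has the form $\{a_1\be_1,\dots,a_k\be_k\}$ with all $a_i$ odd. In that case choose $m^*\in\Lambda$ that is neither pure nor in $(2\Z)^k$. Delete the $a_i\be_i$ for which $m_i^*$ is odd, and add $m^*$.
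\end{proof}

Fix such a set $\Omega=\{m^1,\dots,m^\nu\}\subset\Lambda_w(P)$. It has no proper odd subset, and the $\nu\times k$ matrix $\mathsf A$ with rows $m^a$ has rank $\nu$. Choose $\zeta_a\in\R^d$ such that $\zeta_a\cdot P$ equals $t^{m^a}$ plus terms of smaller weight. For $\beta\in\R^\nu$ and $R>1$ put
\[
\xi_R(\beta)=\sum_a\beta_aR^{-w\cdot m^a}\zeta_a .
\]
Let $\chi(s)=\prod_i\chi_i(s_i)$, where each $\chi_i\in C_c^\infty(\R)$ takes values in $[0,1]$ and the sets $\{\chi_i>\tau\}$, $0<\tau<1$, are intervals. For $L,R>1$ define
\begin{equation}\label{eq:win}
W(\xi)=\sum_{t}\frac{e(\xi\cdot P(t))}{t_1\cdots t_k}\prod_i\chi_i\Big(\frac1L\log\frac{|t_i|}{R^{w_i}}\Big).
\end{equation}
Let $\mathcal W_n$ be the set of finite combinations $\sum_Nc_NH_N^P$ with $\min N\ge n$ and $\sum|c_N|\le2^k$. Since $\chi_i=\int_0^1\one_{\{\chi_i>\tau\}}d\tau$, we have $W\in\mathcal W_n$ when $R$ is large in terms of $n,L$ and $\chi$.

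\begin{lemma}\label{lem:lim}
Let $\varrho$ be the density of the image of the measure $\chi(s)\,ds$ under $\mathsf A$. Suppose that $\beta=\beta(L)$ has positive entries and $-L^{-1}\log\beta_a\to\lambda_a$ as $L\to\infty$. Then
\[
\lim_{L\to\infty}\ \lim_{R\to\infty}L^{\nu-k}\,W(\xi_R(\beta))=2^k(i\pi/2)^\nu\varrho(\lambda).
\]
\end{lemma}

\begin{proof}
Put $t_i=R^{w_i}u_i$. As $R\to\infty$, the phase tends to $\sum_a\beta_au^{m^a}$ uniformly on compact sets, and \eqref{eq:win} is a Riemann sum. By \eqref{eq:parity} and the substitution $u_i=e^{Ls_i}$, the inner limit equals
\[
2^ki^\nu L^{\nu}\int_{\R^k}\chi(s)\prod_a\sin(2\pi\beta_ae^{Lm^a\cdot s})\,ds
=2^ki^\nu\int_{\R^\nu}\varrho(y)\prod_aL\sin(2\pi\beta_ae^{Ly_a})\,dy .
\]
Here $\varrho\in C_c^\infty(\R^\nu)$. Let $\Si(x)=\int_0^x\frac{\sin u}{u}\,du$. The $a$-th factor is the derivative of $\Si(2\pi\beta_ae^{Ly_a})$. These functions are uniformly bounded, and they tend to $\frac\pi2\one_{\{y_a>\lambda_a\}}$ for $y_a\neq\lambda_a$. Integrate by parts once in each variable and use dominated convergence.
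\end{proof}

\subsection{A Rearranged Martingale}
The following is a bounded version of the tree construction in \cite{Ka,GRSY}.

\begin{lemma}\label{lem:tree}
For every $M>1$ there are $J\in\N$, a permutation $\sigma$ of $\{1,\dots,J\}$, and trigonometric polynomials on $\T^J$ of the form $\phi_b(z)=e(z_b)\gamma_b(z_1,\dots,z_{b-1})$, such that $|\sum_b\phi_b|\le1$ everywhere and
\[
\max_{1\le y\le J}\Big|\sum_{\sigma(b)\le y}\phi_b\Big|\ge M
\]
outside a set of measure at most $1/M$.
\end{lemma}

\begin{proof}
Let $n$ be large. Index the coordinates of $\T^J$, where $J=2^n-1$, by the words in $\pm1$ of length less than $n$, listed by increasing length. A point $z$ determines a path of words $\omega_0=\emptyset,\omega_1,\dots,\omega_n$, where $\omega_{i+1}$ is $\omega_i$ followed by the sign of $\cos2\pi z_{\omega_i}$. The variables $Z_i=e(z_{\omega_i})$, $0\le i<n$, are independent and uniform on the circle.

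Let $\tau$ be the first $i$ with $|Z_0+\dots+Z_{i-1}|>n^{2/3}$, and let $\tau=n$ if there is none. Put
\[
\phi_\omega(z)=\tfrac12n^{-2/3}e(z_\omega)\,\one_{\{\omega=\omega_i\text{ for some }i<\tau\}}.
\]
The indicator depends only on the coordinates at proper prefixes of $\omega$, and $|\sum_\omega\phi_\omega|\le1$. By Kolmogorov's inequality, $\tau=n$ with probability at least $1-n^{-1/3}$.

Let $\sigma$ rank the words $\omega=(\varepsilon_1,\varepsilon_2,\dots)$ by the distinct numbers $\vartheta(\omega)=\sum_l\varepsilon_l2^{-l}$. Then $\vartheta(\omega_i)<\vartheta(\omega_n)$ exactly when $\operatorname{Re}Z_i>0$. On $\{\tau=n\}$ we therefore have
\[
\operatorname{Re}\sum_{\vartheta(\omega)<\vartheta(\omega_n)}\phi_\omega=\tfrac12n^{-2/3}\sum_{i<n}\max(\operatorname{Re}Z_i,0).
\]
By the law of large numbers, the right side exceeds $n^{1/3}/8$ with probability tending to one.

Finally, replace every $\phi_\omega$ by its product Fej\'er mean of one large order. This preserves the required form and the bound $|\sum\phi_\omega|\le1$. It changes each $\phi_\omega$ by an arbitrarily small amount in $L^1$.
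\end{proof}

\begin{proposition}\label{prop:big}
For all $M,n$ there are a trigonometric polynomial $\phi$ on some $\T^J$ with $|\phi|\le1$, vectors $\xi^1,\dots,\xi^J\in\R^d$, and $W_1,\dots,W_J\in\mathcal W_n$, such that
\begin{equation}\label{eq:big}
\max_y\Big|\sum_{\kappa\in\Z^J}\widehat\phi(\kappa)\,W_y\Big(\sum_b\kappa_b\xi^b\Big)e(\kappa\cdot z)\Big|\ge M
\end{equation}
for all $z$ outside a set of measure at most $1/M$.
\end{proposition}

\begin{proof}
\textbf{Case 1: $\nu<k$.} Choose $\chi$ with $\chi(0)=1$, so that $\varrho(0)>0$. By Lemma \ref{lem:lim} with $\beta=(1,\dots,1)$, the value $|W(\xi_R(\beta))|$ can be made arbitrarily large. Take $J=1$ and $\phi(z)=e(z)$.

\smallskip
\textbf{Case 2: $\nu=k$.} Now $\varrho(\mathsf As)=\chi(s)/|\det\mathsf A|$. At most $k-1$ elements of $\Omega$ are pure. So there is $i_0$ such that no $m^a$ is a multiple of $\be_{i_0}$. The vector $\eta=(1,\dots,1)-\be_{i_0}$ then satisfies $m^a\cdot\eta\ge1$ for every $a$.

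Take $J,\sigma,\phi_b$ from Lemma \ref{lem:tree}, with a sufficiently large parameter, and let $\phi=\sum_b\phi_b$. Put
\[
s^b=\sigma(b)\be_{i_0}-(\Delta J+1)b\,\eta,\qquad\beta^b_a=e^{-Lm^a\cdot s^b},\qquad\xi^b=\xi_R(\beta^b).
\]
For each $a$, the number $m^a\cdot s^b$ is strictly decreasing in $b$. Every frequency $\kappa$ of $\phi_b$ has $\kappa_b=1$ and $\kappa_{b'}=0$ for $b'>b$. Hence
\[
\sum_{b'}\kappa_{b'}\beta_a^{b'}=(1+o(1))\beta_a^b\qquad(L\to\infty).
\]
The $i_0$-th coordinate of $s^b$ is $\sigma(b)$. So for each $y$ we can choose $\chi$ with $\chi(s^b)=\one_{\{\sigma(b)\le y\}}$ for all $b$. Let $W_y$ be the corresponding multiplier \eqref{eq:win}. The map $\xi_R$ is linear. By Lemma \ref{lem:lim}, as $R\to\infty$ and then $L\to\infty$,
\begin{equation}\label{eq:select}
W_y\Big(\sum_{b'}\kappa_{b'}\xi^{b'}\Big)\longrightarrow c_*\one_{\{\sigma(b)\le y\}}\qquad\text{for every frequency $\kappa$ of }\phi_b,
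\end{equation}
where $c_*=(i\pi)^k/|\det\mathsf A|$. Only finitely many $\kappa$ occur. The sum in \eqref{eq:big} therefore tends uniformly to $c_*\sum_{\sigma(b)\le y}\phi_b(z)$, and Lemma \ref{lem:tree} gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}(ii)}
Let the system be free, and let $\mathcal B$ be $L^\infty(X)$ or $C(X)$. Write $\bH_n^*f=\sup_{\min N\ge n}|\bH_N^Pf|$. We claim that for all $M,n$ there is $g\in\mathcal B$ with
\begin{equation}\label{eq:g}
\|g\|_\infty\le1,\qquad\mu\{\bH_n^*g>M\}>1-1/M .
\end{equation}

Apply Proposition \ref{prop:big} with a much larger value of $M$. By the Rokhlin lemma for free $\Z^d$-actions \cite{KW}, for arbitrarily large $S$ there is a set $E$ whose translates $T^vE$, $v\in\{1,\dots,S\}^d$, are disjoint and cover all but an arbitrarily small part of $X$. For $z\in\T^J$ define
\[
g_z(T^vx)=\phi\big(z+(\xi^b\cdot v)_b\big)\qquad(x\in E,\ v\in\{1,\dots,S\}^d),
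\]
and let $g_z=0$ off the tower. Suppose that $v$ is farther from the boundary of the cube than a distance depending only on the $W_y$. Then $W_y(T)g_z(T^vx)$ is the sum in \eqref{eq:big}, evaluated at $z+(\xi^b\cdot v)_b$. Also $|W_y(T)g_z|\le2^k\bH_n^*g_z$. Taking $S$ large and averaging over $z$ gives \eqref{eq:g} in $L^\infty$. Only finitely many $\bH_N^P$ are involved, and each is continuous for convergence in measure. Lusin's theorem therefore gives \eqref{eq:g} in $C(X)$.

The set
\[
O_n=\big\{f\in\mathcal B:\ \mu\{\bH_n^*f>n\}>1-1/n\big\}
\]
is open. To see that it is dense, fix $f\in\mathcal B$ and $\delta>0$, and take $g$ from \eqref{eq:g}. If $\bH_n^*g(x)>M$, the set of $\tau\in[0,\delta]$ with $\bH_n^*(f+\tau g)(x)\le n$ has length at most $2n/M$. By Fubini's theorem, $f+\tau g\in O_n$ for some $\tau\in[0,\delta]$, provided that $M$ is large.

By Baire's theorem, $\bigcap_nO_n$ is a dense $G_\delta$. For $f$ in this set, the sets $\{\bH_n^*f>n\}$ decrease and their measures tend to one. So each has full measure, which is \eqref{eq:div}.\qed

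\subsection{Proof of Theorem \ref{thm:sq}}
It suffices to obtain \eqref{eq:select}, as $L\to\infty$, with each $W_y$ a dyadic square sum. The rest of the argument is unchanged. We have
\[
H^P_{(N,N)}(\xi)=-4\sum_{t\le N}\frac{\sin2\pi\xi_1t}{t}\sum_{u\le N}\frac{\sin2\pi\xi_2t^2u}{u}.
\]
Suppose that
\[
\xi_1\approx e^{-Ls_1},\qquad\xi_2\approx e^{-L(2s_1+s_2)},\qquad N\approx e^{L\gamma},
\]
where $s_1\in(0.7,0.8)$, $s_2,\gamma\in(0.9,1.1)$ and $\gamma\ne s_2$. Then $\xi_2N^2\to0$ and $\xi_1N\to\infty$. Recall that
\[
\sum_{u\le N}\frac{\sin2\pi\theta u}{u}=\Si(2\pi\theta N)+O(\theta)\qquad(0<\theta\le\tfrac12).
\]
With $t_*=(\xi_2N)^{-1/2}$, it follows that
\[
H^P_{(N,N)}(\xi)=-4\sum_{t\le N}\frac{\sin2\pi\xi_1t}{t}\Si\big(2\pi t^2/t_*^2\big)+o(1).
\]
Split this sum at $t_0=(t_*/\xi_1)^{1/2}$, which satisfies $1<t_0<N$. Note that $\xi_1t_0=t_0/t_*\cdot\xi_1t_*$ and that $\xi_1t_0\approx t_*/t_0\approx e^{L(s_2-\gamma)/4}$.

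If $\gamma>s_2$, the terms $t\le t_0$ contribute $O(\xi_1t_0)=o(1)$. For $t>t_0$, the last factor is $\pi/2+O(t_*^2/t^2)$. Hence $H^P_{(N,N)}(\xi)\to-\pi^2$.

If $\gamma<s_2$, the terms $t\le t_0$ contribute $O(t_0^2/t_*^2)=o(1)$. The last factor has total variation $O(L)$. By partial summation, the terms $t>t_0$ contribute $O(L/(\xi_1t_0))=o(1)$. Hence $H^P_{(N,N)}(\xi)\to0$.

Now take
\[
s_1^b=0.8-\frac b{20J},\qquad s_2^b=1+\frac{\sigma(b)}{20J^2},\qquad\gamma_y=1+\frac{y+1/2}{20J^2}.
\]
Let $\xi^b=(e^{-Ls_1^b},e^{-L(2s_1^b+s_2^b)})$ and $W_y=H^P_{(N_y,N_y)}$, where $N_y\approx e^{L\gamma_y}$ is a power of two. Both $s_1^b$ and $2s_1^b+s_2^b$ are strictly decreasing in $b$, and $\gamma_y>s_2^b$ exactly when $\sigma(b)\le y$. This gives \eqref{eq:select} with $c_*=-\pi^2$.\qed

\subsection{Proof of Theorem \ref{thm:euc}}
Replace the sum in \eqref{eq:win} by an integral. Since $w<0$, for large $R$ the resulting operator is an average of alternating sums of $2^k$ truncations $\mathcal H^P_\varepsilon$ with $\max\varepsilon\le1/n$. Lemma \ref{lem:lim} and Proposition \ref{prop:big} hold with the same proofs.

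Fix a ball with normalized Lebesgue measure. In place of the Rokhlin tower use
\[
g_z(x)=\Theta(x)\,\phi\big(z+(\xi^b\cdot x)_b\big),
\]
where $\Theta\in C_c(\R^d)$ takes values in $[0,1]$ and equals $1$ on a much larger ball. Averaging over $z$ gives the analogue of \eqref{eq:g}. The Baire argument in $C_0(\R^d)$ then gives divergence almost everywhere on the fixed ball. Finally, cover $\R^d$ by countably many balls.\qed

\section{Proofs of Preliminary Lemmas}\label{s7}

\subsection{Proof of Lemma \ref{lem:W}}
One of the $2^k$ orthants contributes at least $2^{-\ell-k}$ to $\Sigma_I(Q)$. Change signs of the variables so that it is the positive one. Partial summation and inclusion--exclusion give a box $\prod_i\{1,\dots,M_i\}$, with $M_i\le2^{j_i}$, on which the sum of $e(Q)$ has modulus $\gtrsim2^{|j|-\ell}$. In particular $M_i\gtrsim2^{j_i-\ell}$. If $C_0$ is large, the first alternative in Theorem \ref{thm:C} is excluded. We obtain $q\le2^{C\ell}$ and $|\beta_m|2^{m\cdot j}\le2^{C\ell}$, with $C$ independent of $C_0$. This proves (1).

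Let $F(t)=e(\sum_m\beta_mt^m)/(t_1\cdots t_k)$. For $|t|\in I$ we have $|F|\lesssim2^{-|j|}$ and $|\nabla F|\lesssim2^{C\ell-\min j-|j|}$. On each residue class modulo $q$, compare the sum of $F$ with its integral. This gives
\[
\Sigma_I(Q)=G\cdot\cI_I\Big(\sum_m\beta_mt^m\Big)+O(q\,2^{C\ell-\min j}),
\]
where $G$ is a normalized complete exponential sum, so $|G|\le1$. For large $C_0$ the error is at most $2^{-\ell-1}$, which proves (2).

If we delete from the phase all terms with $m_i$ odd, the integral vanishes. This changes the integral by $O(\sum_{m_i\text{ odd}}|\beta_m|2^{m\cdot j})$. Hence (3) follows from (2).\qed

\subsection{Proof of Lemma \ref{lem:gate}}
Put $U_i=T^{u_i}$ and $G_n=\prod_{i=1}^k\Gamma_{\ell,n_i}(U_i)$ for $n\in\N^k$. Throughout, $\epsilon$ may be replaced by a fixed multiple of itself.

\medskip\noindent\textbf{Step 1. Square functions.}
For finitely many coefficients $|c_n|\le1$, the function $\sum_{n>A\ell}c_n\varphi_{\ell,n}$ is a Mikhlin multiplier of norm $O(\ell)$, supported in $|\beta|\le2^{-A_0\ell}$. By Theorem \ref{thm:B} and Calder\'on's transference principle,
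\[
\Big\|\sum_nc_n\Gamma_{\ell,n}(U_i)\Big\|_{p\to p}\lesssim2^{\epsilon\ell}.
\]
This bound extends to Hilbert-valued functions by the Marcinkiewicz--Zygmund theorem. Compose $k$ such operators with independent random signs. Khintchine's inequality and duality give, for Hilbert-valued functions,
\begin{equation}\label{eq:LP}
\Big\|\Big(\sum_n|G_nf|^2\Big)^{1/2}\Big\|_p\lesssim2^{\epsilon\ell}\|f\|_p,\qquad
\Big\|\sum_nG_nf_n\Big\|_p\lesssim2^{\epsilon\ell}\Big\|\Big(\sum_n|f_n|^2\Big)^{1/2}\Big\|_p .
\end{equation}
Apply the first inequality to an $\ell^2$-valued function $(f_j)_j$. This shows that any family drawn from the $G_n$, with repetitions allowed, has $\cR_p\lesssim2^{\epsilon\ell}$. The first assertion of the lemma follows.

\medskip\noindent\textbf{Step 2. Reduction.}
It is enough to estimate the rectangular sums of $F_n=D_n(T)G_nf$. For a product gate, reindex by $n_i=a_ij_i$ and put $D_n=0$ at the unused indices. For a strip gate, the relevant $j$ lie on at most $2\ell+1$ lines parallel to $w$. On each line the points of $\N^2$ form an increasing chain, along which $n=m\cdot j$ is strictly increasing. Rectangles cut out initial segments that exhaust the chain. So each line is an instance of the case $k=1$.

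Normalize $\cR_p(D)=1$. By \eqref{eq:nest}, $F_n$ is fixed by the operator $G_n$ of level $\ell+1$. The two inequalities \eqref{eq:LP} give, for every finite set $\mathcal J$ and $|c_n|\le1$,
\begin{equation}\label{eq:unc}
\Big\|\sum_{n\in\mathcal J}c_nF_n\Big\|_p\lesssim2^{\epsilon\ell}\Big\|\Big(\sum_{n\in\mathcal J}|G_nf|^2\Big)^{1/2}\Big\|_p\lesssim2^{2\epsilon\ell}\|f\|_p .
\end{equation}
In particular, $\sum_nF_n$ converges unconditionally in $L^p$, and \eqref{eq:unc} holds for infinite $\mathcal J$ as well.

\medskip\noindent\textbf{Step 3. Large scales.}
Let $q_*=(2^\ell)!$. Choose $n_*=2^\kappa$, with $\kappa=O(\ell)$, such that $n_*\ge(A+3)\ell+\log_2q_*$. For $n>n_*$ put
\[
\Pi_n(\theta)=\sum_{b\in\Z}\psi\big(2^{n+\ell+1}(\theta-b/q_*)\big).
\]
If $n'>n_*$ and $\Gamma_{\ell,n'}(\theta)\ne0$, then $2^{-n'-\ell-1}\le\operatorname{dist}(\theta,q_*^{-1}\Z)\le2^{-n'+\ell+1}$. Therefore
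\begin{equation}\label{eq:cut}
(1-\Pi_n)\Gamma_{\ell,n'}=\one_{\{n'\le n\}}\Gamma_{\ell,n'}\qquad\text{if }n,n'>n_*,\ \ n\equiv n'\pmod{2\ell+3}.
\end{equation}
By Poisson summation,
\[
\Pi_n(U_i)=\sum_{y\in\Z}\lambda\widehat\psi(\lambda y)\,U_i^{q_*y},\qquad\lambda=2^{-n-\ell-1}q_*\le1 .
\]
These are smooth ergodic averages for $U_i^{q_*}$. They are dominated by a constant times its two-sided ergodic maximal operator $M_i$. By the Dunford--Zygmund theorem \cite{Du,Zy}, their products converge almost everywhere on $L^p$ as all the indices tend to infinity.

\medskip\noindent\textbf{Step 4. Small scales and conclusion.}
Partition $\N^k$ into $O(\ell^k)$ sets $\mathcal J$ of the following kind. For some $S\subset\{1,\dots,k\}$, the coordinates $n_i$ with $i\notin S$ are at most $n_*$. Each coordinate $n_i$ with $i\in S$ exceeds $n_*$ and lies in a fixed class modulo $2\ell+3$. Fix one such $\mathcal J$ and put
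\[
Y_N=\sum_{n\in\mathcal J,\ n_i\le N_i\ (i\notin S)}F_n .
\]
We use the Rademacher--Menshov argument. The range of the coordinates $i\notin S$ is a disjoint union of dyadic boxes, at most one of each of $O(\kappa^k)$ shapes. For a fixed shape, Khintchine's inequality and \eqref{eq:unc} bound the square function of the sums over the boxes. Hence
\[
\Big\|\sup_N|Y_N|\Big\|_p\lesssim2^{\epsilon\ell}\|f\|_p .
\]
For $i\in S$, let $N_i'$ be the largest allowed value of $n_i$ not exceeding $N_i$. If there is none, the partial sum is zero. By \eqref{eq:cut},
\[
\sum_{n\in\mathcal J,\ n\le N}F_n=\prod_{i\in S}\big(I-\Pi_{N_i'}(U_i)\big)Y_N .
\]
The right side is dominated by $C\prod_{i\in S}(I+M_i)\big(\sup_N|Y_N|\big)$, which gives the maximal inequality. Once $\min N\ge n_*$, the function $Y_N$ no longer depends on $N$. Step 3 then gives almost everywhere convergence. Summing over the sets $\mathcal J$ completes the proof.\qed

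\end{document}
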